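\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\CP}{\mathcal O}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Leb}{Leb}

\title[The range of the Elliott invariant for twisted partial automorphisms]{Cuntz--Pimsner algebras of partial automorphisms twisted by vector bundles: The range of the Elliott invariant}
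\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L35, 37B05, 46L08, 46L80}
\keywords{Partial automorphisms, $C^*$-correspondences, classification of nuclear $C^*$-algebras}

\begin{document}

\begin{abstract}
We show that every unital stably finite classifiable $C^*$-algebra is the Cuntz--Pimsner algebra of a minimal homeomorphism twisted by a line bundle, over a space of dimension at most three. Partial automorphisms of locally compact spaces give all stably projectionless classifiable $C^*$-algebras with continuous scale. Up to stable isomorphism, twisted partial automorphisms therefore exhaust the stably finite classifiable $C^*$-algebras. This settles the stably finite case of a question of Kettner, and confirms a possibility raised by Forough, Jeong and Strung. In contrast, every Kirchberg algebra in this class is unital and absorbs a UHF algebra. We determine exactly which Kirchberg algebras with finitely generated $K$-theory occur.
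\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classification theorem for simple nuclear $C^*$-algebras turns the search for models into a problem about $K$-theory and traces. If a construction produces classifiable algebras with all possible invariants, then it describes all classifiable algebras. In this way Li showed that each of them comes from a twisted \'etale groupoid \cite{Li}. Ivanov and Raad \cite{IR} and Evington and Sibbel \cite{ES} have recently obtained untwisted principal groupoids. The stably finite models of \cite{Li,IR} are assembled from inductive systems.

It is natural to ask for more, namely for a model generated by a single transformation. Cantor minimal systems realize all simple dimension groups other than $\Z$ \cite{HPS}. Deeley, Putnam and Strung obtained the Jiang--Su algebra by breaking an orbit of a minimal homeomorphism \cite{DPS18}. They went on to realize large families of algebras which either have real rank zero, or are projectionless with finitely many extremal traces \cite{DPS24}. Crossed products by homeomorphisms of compact spaces cannot give everything, since their $K_1$-group is never zero.

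Two enlargements of the class of crossed products have been proposed. Adamo, Archey, Forough, Georgescu, Jeong, Strung and Viola twist a homeomorphism by a vector bundle \cite{AAF}. Kettner allows a partial automorphism $\theta\colon U\to V$ of a locally compact space $X$ and a vector bundle $\V$ over $U$ \cite{K1}. These data define a $C^*$-correspondence $\Gamma_0(\V,\theta)$, whose Cuntz--Pimsner algebra is classifiable if $\theta$ is minimal and $X$ is compact, infinite and finite-dimensional \cite{K2}. Kettner asks for the range of the Elliott invariant on this class \cite[Question (2)]{K2}. Forough, Jeong and Strung suggest that line bundles, combined with orbit-breaking, might exhaust the stably finite range \cite[Introduction]{FJS}. We prove that they do, and that no orbit needs to be broken in the unital case.

\begin{mainthm}\label{thm:A}
Let $A$ be a stably finite classifiable $C^*$-algebra.
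\begin{enumerate}
\item If $A$ is unital, then there are a minimal homeomorphism $\alpha$ of a compact metrizable space $X$ with $\dim X\le3$ and a line bundle $L$ over $X$ such that $A\cong\CP(\Gamma(L,\alpha))$.
\item If $A$ is stably projectionless with continuous scale, then there are a free minimal partial automorphism $\theta\colon U\to V$ of a second countable locally compact Hausdorff space $X$ with $\dim X\le3$ and a line bundle $L$ over $U$ such that $A\cong\CP(\Gamma_0(L,\theta))$.
\end{enumerate}
In every case $A$ is stably isomorphic to the Cuntz--Pimsner algebra of a free minimal partial automorphism twisted by a line bundle.
\end{mainthm}

No assumption is made on the $K$-groups, the trace simplex or the pairing. Thus the Jiang--Su algebra and all UHF algebras come from twisted minimal homeomorphisms, and the Razak--Jacelon algebra comes from a twisted partial automorphism. The gauge action shows that every algebra in (1) or (2) carries a circle action whose fixed point algebra is a $C^*$-diagonal.

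Bundles of higher rank produce Kirchberg algebras \cite{AAF}. It turns out that they do not produce all of them.

\begin{mainthm}\label{thm:B}
\leavevmode
\begin{enumerate}
\item If $\CP(\Gamma_0(\V,\theta))$ is simple and purely infinite, then $X$ is compact, $\theta$ is a homeomorphism of $X$, and both $K$-groups are uniquely $p$-divisible for some prime $p$. In particular the algebra absorbs $M_{p^\infty}$, and it is not stably isomorphic to $\CP_\infty$.
\item Let $A$ be a unital UCT Kirchberg algebra with the following property:
\begin{itemize}
\item[$(*)$] for some $n\ge2$ both $K$-groups of $A$ are uniquely $n$-divisible, and $\Z/(n-1)$ is a quotient of $K_0(A)$.
\end{itemize}
Then $A\cong\CP(\Gamma(\V,\alpha))$ for a minimal homeomorphism $\alpha$ of a finite-dimensional compact metrizable space. This applies with $n=2$ whenever $A$ absorbs $M_{2^\infty}$.
\item A Kirchberg algebra of the form $\CP(\Gamma_0(\V,\theta))$ with finitely generated $K$-theory satisfies $(*)$.
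\end{enumerate}
\end{mainthm}

Two questions remain open. The non-unital stably finite algebras outside Theorem~\ref{thm:A}(2) are realized only up to stable isomorphism. For Kirchberg algebras with infinitely generated $K$-theory there is a gap between parts (1) and (2) of Theorem~\ref{thm:B}.

Several ingredients of the proofs are adaptations of known ideas. We describe $K$-theory and traces by a mapping torus, after Paschke \cite{Pas} and Exel \cite{Exel}. The trace simplex is produced by a dynamical version of Thomsen's approximation of Markov operators \cite{Tho}. Generic cocycles are used as in \cite{JP,GW}. Blowing up orbits goes back to Denjoy and Floyd \cite{Flo}, and is used to prescribe $K$-theory in \cite{DPS24}. Invariant lines appear in \cite{DPS18}, and line bundles account for the torsion of $K_0$ in \cite{Li}. The main new point is that one line bundle can realize an arbitrary extension of $K_0/\mathrm{torsion}$ by the torsion subgroup, together with an arbitrary class of the unit. The extension class is recorded by the restrictions of the bundle to the fibers over a blown-up orbit, at a sequence of returns to a fixed point of the space.

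\subsection{Summary of the paper}
Section~\ref{sec:prelim} collects background. Section~\ref{sec:K} computes $K$-theory and the pairing for line bundles. In Section~\ref{sec:dyn} we construct one-dimensional minimal systems with prescribed invariant measures, cohomology and rotation numbers. Section~\ref{sec:finite} adds the line bundle and proves Theorem~\ref{thm:A}. Theorem~\ref{thm:B} is proved in Section~\ref{sec:infinite}.

\section{Classification, partial automorphisms and minimal systems}\label{sec:prelim}

All spaces are second countable, locally compact and Hausdorff. Cohomology is \v Cech cohomology, with integer coefficients unless others are shown. Both cohomology and $K$-theory have compact supports.

\subsection{Classifiable $C^*$-algebras}
A $C^*$-algebra is \emph{classifiable} if it is separable, simple, nuclear, $\mathcal Z$-stable and satisfies the UCT. A separable simple non-elementary algebra of finite nuclear dimension is $\mathcal Z$-stable \cite{Win12,Tik}. We write $T(A)$ for the tracial state space and $\rho_A\colon K_0(A)\to\Aff T(A)$ for the pairing.

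A stably projectionless classifiable algebra has \emph{continuous scale} if $T(A)$ is compact and all densely finite lower semicontinuous traces are bounded. Every stably finite classifiable algebra is stably isomorphic to one which is either unital, or stably projectionless with continuous scale \cite{EGLN}. For these two kinds of algebra $T(A)$ is a nonempty metrizable Choquet simplex.

\begin{theorem}[\cite{Phi,GLN,CGSTW,GL}]\label{thm:class}
Unital classifiable $C^*$-algebras are determined up to isomorphism by $(K_0,[1],K_1,T,\rho)$. Stably projectionless classifiable $C^*$-algebras with continuous scale are determined by $(K_0,K_1,T,\rho)$, and for them $\rho(K_0)$ contains no strictly positive function.
\end{theorem}

For the last assertion see also the appendix of \cite{IR}.

\subsection{Twisted partial automorphisms}
Let $\theta\colon U\to V$ be a homeomorphism between open subsets of $X$, and let $\V$ be a vector bundle over $U$ with nonzero fibers. The correspondence $\E=\Gamma_0(\V,\theta)$ is the Hilbert $C_0(X)$-module of sections vanishing at infinity, with left action $\varphi(a)\xi=\xi\,(a\circ\theta)$. Its Katsura ideal is $C_0(V)$ \cite[Lemma 3.12]{K1}. We drop the subscript $0$ if $U$ is compact.

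The algebra $\CP(\E)$ is separable, nuclear and satisfies the UCT \cite{Kat}. If it is simple, then $\theta$ is minimal, and the converse holds when $\theta$ is free \cite[Proposition 4.11, Corollary 4.17]{K1}. If $\theta$ is free and $\V$ is a line bundle, then restriction to $C_0(X)$ identifies the tracial states with the invariant probability measures. This is \cite[Proposition 4.23]{K1} for compact $X$. It holds in general because $\CP(\E)$ comes from a twisted principal \'etale groupoid \cite[II.5.4]{Ren}.

Minimal homeomorphisms of infinite finite-dimensional compact spaces give classifiable algebras, which are purely infinite if the bundle has constant rank at least two \cite{AAF}. For the remaining partial automorphisms we use the following observation; compare \cite{K2}.

\begin{lemma}\label{lem:ash}
Suppose that $\theta$ is minimal and is not a homeomorphism of a compact space $X$. Then $\CP(\E)$ is an inductive limit of subhomogeneous algebras, and its nuclear dimension is at most $\dim X$.
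\end{lemma}
\begin{proof}
Let $W$ be open with compact closure contained in $U$. If the orbits of $\theta|_W$ had unbounded length, there would be a nonempty compact $C\subset\overline W$ with $\theta(C)\subset C$. Then $\bigcap_n\theta^n(C)$ would be a nonempty compact invariant subset of $U\cap V$, and hence equal to $X$. This is excluded.

The points whose $\theta|_W$-orbit has at least $k$ elements form an open invariant set. By \cite[Proposition 4.11]{K1}, the algebra of $\theta|_W$ has a finite composition series whose factors correspond to the orbits of length exactly $k$. The Fock representation identifies such a factor with the section algebra of a matrix bundle over the locally closed set of initial points of these orbits. So the algebra of $\theta|_W$ is subhomogeneous, and has decomposition rank at most $\dim X$ by \cite{Win04}. Finally, $\CP(\E)$ is the inductive limit of these algebras \cite[Proposition 4.9]{K1}.
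\end{proof}

\subsection{Minimal systems}
A \emph{system} $(X,\alpha)$ is a minimal homeomorphism of an infinite compact space. Its simplex of invariant probability measures is $M^1_\alpha(X)$. A Borel set is \emph{null} if it has measure zero for all of them. Closed null sets are nowhere dense. The system has the \emph{small boundary property} (SBP) if the open sets with null boundary form a base. Finite-dimensional systems have the SBP \cite{Lin}, and the SBP passes to inverse limits.

\begin{lemma}\label{lem:towers}
Let $(X,\alpha)$ have the SBP, let $C$ be closed and null, and let $h\in\N$. There are finitely many open sets $B_i$ and integers $h_i\ge h$ such that the sets $\alpha^n(B_i)$, $0\le n<h_i$, are pairwise disjoint, miss $C$, and cover $X$ up to a null set. Keeping the heights, one can subdivide the $B_i$ into sets of arbitrarily small diameter. For $\varepsilon>0$ there are compact $B_i'\subset B_i$ whose towers have total measure greater than $1-\varepsilon$ for all invariant measures.
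\end{lemma}
\begin{proof}
Take a small closed set with nonempty interior and null boundary, and partition it by the first return time. Remove the points whose orbit segment, up to the return, meets $C$ or the boundary. Subdivide using sets with null boundary. The last assertion follows from compactness of $M^1_\alpha(X)$.
\end{proof}

Choose $\chi_i\in C_c(B_i,[0,1])$ equal to one on $B_i'$. The \emph{tent function} with slopes $s_i\ge0$ is
\[
g(\alpha^nx)=\chi_i(x)\,s_i\min(n,h_i-n)\qquad(x\in B_i,\ 0\le n<h_i),
\]
extended by zero. It is continuous, and $\norm{g\circ\alpha-g}\le\max_is_i$.

A \emph{line} in a system is an injective continuous map $\lambda\colon\R\to X$ with $\lambda(t+1)=\alpha(\lambda(t))$. Its image is null. To lift a line to an extension $(X',\alpha')$, it suffices to lift $\lambda|_{[0,1]}$ to a path $\lambda'$ with $\lambda'(1)=\alpha'(\lambda'(0))$.

The sphere $S^3$ has a minimal uniquely ergodic diffeomorphism \cite{FH}. As in \cite{DPS18}, this system contains a line. Indeed, consider the complete metric space of all equivariant continuous maps $\lambda\colon\R\to S^3$. The condition that $\lambda(s)\ne\lambda(t)$ for all $s,t\in[-n,n]$ with $|s-t|\ge1/n$ is open. It is also dense. Pairs with $t-s$ near a nonzero integer are separated because there are no periodic points. The other pairs lie in finitely many products of short intervals which are disjoint modulo $\Z$, and such arcs can be made disjoint by general position. Now apply Baire's theorem.

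\section{$K$-theory and the pairing with traces}\label{sec:K}

In this section $\E=\Gamma_0(L,\theta)$ for a line bundle $L$ over $U$.

\subsection{The mapping torus}
The mapping torus $\Sigma_\theta$ is the space determined by
\[
C_0(\Sigma_\theta)=\{h\in C_0(X\times[0,1]):h(\cdot,0)\in C_0(V),\ h(\cdot,1)=h(\cdot,0)\circ\theta\},
\]
where functions in $C_0(U)$ are extended by zero. Its cohomology lies in a long exact sequence with the maps
\[
\delta_q=\mathrm{incl}-\theta^*\colon H^q(V)\to H^q(X).
\]
An element of $H^1(\Sigma_\theta)$ is the homotopy class of a function $g\colon\Sigma_\theta\to\T$ tending to $1$ at infinity. Let $w_g(x)$ be the \emph{winding} of $t\mapsto g(x,t)$, that is, the change of argument divided by $2\pi$. For an invariant probability measure $\mu$ the \emph{rotation number} $\rot(g)(\mu)=\int w_g\,d\mu$ depends only on the class of $g$.

The twisted version of $C_0(\Sigma_\theta)$ is defined as follows. Put $D=\K(C_0(X)\oplus\E)$, which contains $C_0(X)$ as a full corner, and
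\[
\M=\{(a,f)\in C_0(V)\oplus C([0,1],D):f(0)=a\oplus0,\ f(1)=0\oplus\varphi(a)\}.
\]
Writing $S$ for suspension, we have an extension
\begin{equation}\label{eq:ext}
0\to SD\to\M\to C_0(V)\to0.
\end{equation}
Up to sign its boundary map is $\mathrm{incl}-[\E]\colon K^*(V)\to K^*(X)$, where $[\E]\xi=[L]\cdot\theta^*\xi$. Taking fiberwise determinants of unitaries defines a homomorphism $\det\colon K_1(\M)\to H^1(\Sigma_\theta)$.

The universal representation maps $D$ into $M_2(\CP(\E))$, and takes $f(0)$ and $f(1)$ to $a\oplus0$ and $0\oplus a$. Conjugating by a scalar path of rotations from the identity to the flip, we obtain a $*$-homomorphism $\M\to C(\T,M_2(\CP(\E)))$. Let
\[
\Theta\colon K_i(\M)\to K_i(S\CP(\E))\cong K_{1-i}(\CP(\E))
\]
be the induced map, taken modulo the constant loops.

\begin{proposition}\label{prop:thom}
The map $\Theta$ is an isomorphism. If a tracial state $\tau$ restricts to the measure $\mu$, then $\tau(\Theta(x))=\rot(\det x)(\mu)$ for all $x\in K_1(\M)$.
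\end{proposition}
\begin{proof}
Let $\mathcal T$ be the Toeplitz algebra of $\E$, with its maps $\pi\colon C_0(X)\to\mathcal T$ and $\psi\colon\K(\E)\to\mathcal T$. Let $\mathcal I$ be the kernel of $\mathcal T\to\CP(\E)$. By \cite[Section 8]{Kat}, the $*$-homomorphisms $\pi$ and $\pi-\psi\varphi\colon C_0(V)\to\mathcal I$ induce isomorphisms in $K$-theory. Put
\[
Q=\{g\in C([0,1],M_2(\mathcal T)):g(0)-g(1)\in M_2(\mathcal I)\},\qquad Q_\partial=\{(g(0),g(1)):g\in Q\}.
\]
The constant functions give split injections of $K_*(\mathcal T)$ into $K_*(Q)$ and $K_*(Q_\partial)$. The second cokernel is $K_*(\mathcal I)$. The first is $K_*(S\CP(\E))$, because $\{g\in Q:g(1)=0\}$ maps onto $SM_2(\CP(\E))$ with contractible kernel. The six-term sequence of
\[
0\to SM_2(\mathcal T)\to Q\to Q_\partial\to0
\]
remains exact after dividing out these two copies of $K_*(\mathcal T)$.

The construction of $\Theta$, applied to the Toeplitz representation, maps \eqref{eq:ext} into this extension. On the ideals it is an isomorphism in $K$-theory, since $\pi$ is. On the quotients it is $(\pi,\psi\varphi)$. This is the orthogonal sum of $(\pi-\psi\varphi,0)$ and a map into the constants, so it induces an isomorphism onto $K_*(\mathcal I)$. By the five lemma $\Theta$ is an isomorphism.

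Under Bott periodicity, $\tau$ takes a smooth unitary loop $v$ to $\frac1{2\pi i}\int_0^1(\tau\otimes\Tr)(v'v^*)\,dt$. The scalar rotation contributes nothing to this integral. On $D$ the trace $\tau\otimes\Tr$ is the $\mu$-integral of the fiberwise trace. The formula follows.
\end{proof}

From now on we identify $K_1(\M)$ with $K_0(\CP(\E))$.

Suppose that $\sigma$ is a section of $L$ of norm one over an open set $U'\subset U$, and put $\theta'=\theta|_{U'}$. For $\frac12\le t\le1$ and $x\in U'$ let $p_t(x)$ be the projection onto the vector
\[
\bigl(\cos\pi(t-\tfrac12),\ \sin\pi(t-\tfrac12)\,\sigma(x)\bigr)\in\C\oplus L_x .
\]
Define a $*$-homomorphism $j_\sigma\colon C_0(\Sigma_{\theta'})\to\M$ by $j_\sigma(h)=(h(\cdot,0),f)$, where $f(t)=h(\cdot,2t)\oplus0$ for $t\le\frac12$ and $f(t)=h(\cdot,1)p_t$ for $t\ge\frac12$. Applying it to circle-valued functions gives a homomorphism
\begin{equation}\label{eq:Phi}
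\Phi_\sigma\colon H^1(\Sigma_{\theta'})\to K_0(\CP(\E)).
\end{equation}
The composition $\det\circ\,\Phi_\sigma$ is the map induced by the open inclusion $\Sigma_{\theta'}\subset\Sigma_\theta$. If $X$ is compact, then $\Phi_\sigma$ sends the class of $e^{2\pi it}$ to $[1]$.

\subsection{Spaces of dimension at most three}
\begin{lemma}\label{lem:K3}
Assume that $\dim X\le3$, that $H^2(\Sigma_\theta)=0$, that $\delta_3$ is injective and that $\det$ is surjective. Assume also that one of the following holds.
\begin{enumerate}
\item $H^0(\Sigma_\theta)=0$. In this case put $c=0$.
\item $(X,\theta)$ is a system, and the class $c$ of $c_1(L)$ in $\coker\delta_2$ has infinite order.
\end{enumerate}
Then $K_1(\CP(\E))\cong\coker\delta_3$, and there is an exact sequence
\[
0\to(\coker\delta_2)/\Z c\to K_0(\CP(\E))\xrightarrow{\ \det\ }H^1(\Sigma_\theta)\to0 .
\]
The first map sends the first Chern class of a rank zero element of $K^0(X)$ to the image of that element.
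\end{lemma}
\begin{proof}
In dimension at most three there are natural exact sequences $0\to H^2\to K^0\to H^0\to0$ and $0\to H^3\to K^1\to H^1\to0$. Multiplication by a line bundle is the identity on the outer terms. So $\kappa_i=\mathrm{incl}-[\E]\colon K^i(V)\to K^i(X)$ induces the maps $\delta_q$ on them. Since $H^2(\Sigma_\theta)=0$, the map $\delta_1$ is surjective and $\delta_2$ is injective. The snake lemma gives exact sequences
\begin{gather*}
0\to\ker\kappa_0\to\ker\delta_0\to\coker\delta_2\to\coker\kappa_0\to\coker\delta_0\to0,\\
0\to\ker\kappa_1\to\ker\delta_1\to\coker\delta_3\to\coker\kappa_1\to0 .
\end{gather*}
In case (1) we have $\ker\delta_0=0$. In case (2) we have $\ker\delta_0=\Z$, and the connecting map sends $1$ to $-c$. In both cases $\ker\kappa_0=0$, so $K_1(\CP(\E))\cong\coker\kappa_1$.

The determinant maps the sequence $0\to\coker\kappa_0\to K_0(\CP(\E))\to\ker\kappa_1\to0$ to the sequence $0\to\coker\delta_0\to H^1(\Sigma_\theta)\to\ker\delta_1\to0$. Since it is surjective, $\ker\kappa_1\to\ker\delta_1$ is bijective. Hence $\coker\kappa_1\cong\coker\delta_3$, and $\ker(\det)$ is the kernel of $\coker\kappa_0\to\coker\delta_0$.
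\end{proof}

\section{Minimal systems with prescribed measures and cohomology}\label{sec:dyn}

Let $(X,\alpha)$ be a system. We identify $X$ with $X\times\{1\}\subset\Sigma_\alpha$. The \emph{loop} of a line $\lambda$ is the embedded circle
\[
\Lambda=(\lambda[0,1]\times\{1\})\cup(\{\lambda(1)\}\times[0,1])\subset\Sigma_\alpha .
\]
The function $e^{2\pi it}$ has degree $\pm1$ on $\Lambda$, so $H^1(\Sigma_\alpha)\to H^1(\Lambda)$ is surjective. The goal of this section is the following result.

\begin{theorem}\label{thm:base}
Let $H$ be a countable torsion-free abelian group, $T$ a nonempty metrizable Choquet simplex, and $\rho\colon H\to\Aff T$ a homomorphism with $\rho(u)=1$ for some $u\in H$. There is a system $(X,\alpha)$ with $\dim X\le1$ and $H^2(\Sigma_\alpha)=0$ such that
\[
\bigl(H^1(\Sigma_\alpha),\,[e^{2\pi it}],\,M^1_\alpha(X),\,\rot\bigr)\cong(H,u,T,\rho).
\]
If $H=H'\oplus\Z u$, then the system can be chosen to contain a line such that $H'$ is the kernel of $H^1(\Sigma_\alpha)\to H^1(\Lambda)$.
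\end{theorem}

\subsection{The simplex of invariant measures}
\begin{proposition}\label{prop:simplex}
Let $(Z,\zeta)$ be a finite-dimensional system with a unique invariant measure $\mu$, and let $T$ be as above. There is a finite-dimensional system $(X,\alpha)$ with $M^1_\alpha(X)\cong T$ and a factor map $X\to Z$ which induces an isomorphism in cohomology. A given line in $Z$ can be lifted to $X$.
\end{proposition}
\begin{proof}
By \cite{LL}, $T$ is an inverse limit of finite-dimensional simplices $\Delta_m$ under affine surjections $\kappa_m\colon\Delta_{m+1}\to\Delta_m$. Let $q_m\colon T\to\Delta_m$ be the projections. Put $I=[0,1]$. Choose points $s_e\in I$, indexed by the vertices $e$ of $\Delta_m$, and a path $b_m\colon I\to\Delta_m$ with $b_m(s_e)=e$.

Let $X_m=Z\times I$ and $\gamma=\zeta\times\id$. For real $f\in C(X_m)$ put $Ef(t)=\int f(x,t)\,d\mu(x)$, and let $L_mf\in\Aff\Delta_m$ have the value $Ef(s_e)$ at $e$. Functions on $I$ are also regarded as functions on $X_m$. By unique ergodicity, $f-Ef$ is a uniform limit of functions $h\circ\gamma-h$.

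\emph{Step 1.} Given a finite set $\F_m\subset C(X_m,\R)$ and $\varepsilon_m>0$, we find a map $\pi_m\colon X_{m+1}\to X_m$ over $Z$ such that for all $f\in\F_m$:
\begin{enumerate}
\item[(a)] $\norm{f\circ\gamma^{\pm1}\circ\pi_m-f\circ\pi_m\circ\gamma^{\pm1}}<\varepsilon_m$;
\item[(b)] $\norm{E(f\circ\pi_m)-(L_mf)\circ\kappa_m\circ b_{m+1}}<\varepsilon_m$;
\item[(c)] $E(f\circ\pi_m)$ is strictly positive if $f\ge0$ and $f\ne0$.
\end{enumerate}
For small $\eta>0$ consider the probability measures
\[
\nu_t=(1-\eta)\sum_e\kappa_m(b_{m+1}(t))_e\,\delta_{s_e}+\eta\Leb
\]
on $I$, where the subscript $e$ denotes a barycentric coordinate. Let $g(\cdot,t)\colon I\to I$ be the quantile function of $\nu_t$. It maps $\Leb$ to $\nu_t$, and $g(0,t)=0$. Since $\nu_t\ge\eta\Leb$, the function $g$ is jointly continuous.

Let $\omega\colon Z\to I$ be a tent function with slopes $2/h_i$, and put $\pi_m(x,t)=(x,g(\omega(x),t))$. As $h\to\infty$ and $\varepsilon\to0$ in Lemma~\ref{lem:towers}, we have $\norm{\omega\circ\zeta-\omega}\to0$ and $\omega_*\mu\to\Leb$. This gives (a). Every limit point of $(\id,\omega)_*\mu$ is $\gamma$-invariant, and therefore equals $\mu\times\Leb$. Hence $E(f\circ\pi_m)(t)\to\int f\,d(\mu\times\nu_t)$ uniformly in $t$, which gives (b) and (c). If a line $\lambda$ is given, we take $\omega=0$ on $\lambda[0,1]$.

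\emph{Step 2.} Choose $\F_m$, $\varepsilon_m$ and $\pi_m$ inductively, subject to the following conditions.
\begin{itemize}
\item For $f\in\F_m$, the set $\F_{m+1}$ contains $f\circ\pi_m$, $f\circ\gamma^{\pm1}\circ\pi_m$, and a function $h$ with $\norm{f\circ\pi_m-E(f\circ\pi_m)-(h\circ\gamma-h)}<\varepsilon_m$.
\item $\F_m$ contains $a\circ b_m$ whenever $a\in\Aff\Delta_m$ is the pullback of a barycentric coordinate of some $\Delta_n$, $n\le m$.
\item Each $C(X_m,\R)$ has a dense sequence whose members, after pulling back, eventually lie in the sets $\F_k$. This sequence includes nonnegative functions whose open supports form a base.
\item $\varepsilon_{m+1}\le\varepsilon_m/2$, and $4\varepsilon_{m+1}<\min E(f\circ\pi_m)$ for every nonzero $f\ge0$ in $\F_m$.
\end{itemize}
Let $X=\varprojlim(X_m,\pi_m)$, with projections $p_m$. Then $\dim X\le\dim Z+1$, and $X\to Z$ is an isomorphism in cohomology. By (a) and Elliott's approximate intertwining \cite[Section 2.3]{Ror}, there is a homeomorphism $\alpha$ of $X$ with
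\[
f\circ p_m\circ\alpha=\lim_kf^{(k)}\circ\gamma\circ p_k,
\]
where $f^{(k)}$ is the pullback of $f\in C(X_m)$ to $X_k$. It covers $\zeta$, and $\norm{f\circ p_m\circ\alpha-f\circ\gamma\circ p_m}\le2\varepsilon_m$ for $f\in\F_m$. The points $(\lambda(t),0)\in X_m$, $t\in[0,1]$, are compatible and define a lift of the line.

\emph{Step 3.} By (b), $\norm{L_{m+1}(f\circ\pi_m)-(L_mf)\circ\kappa_m}<\varepsilon_m$ for $f\in\F_m$. So
\[
\Psi(f\circ p_m)=\lim_k(L_kf^{(k)})\circ q_k
\]
defines a unital positive linear map $\Psi\colon C(X,\R)\to\Aff T$, with $\norm{\Psi(f\circ p_m)-(L_mf)\circ q_m}\le2\varepsilon_m$ for $f\in\F_m$. It is $\alpha$-invariant by (a), because $L_k(f\circ\gamma)=L_kf$. It has dense range, because $L_m(a\circ b_m)=a$. Thus its dual is a continuous affine injection $T\to M^1_\alpha(X)$.

Let $\nu\in M^1_\alpha(X)$ and $f\in\F_m$. Using the function $h$ from Step 2, and then (b) and the surjectivity of $q_m$, we obtain
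\[
\nu(f\circ p_m)\le\max E(f\circ\pi_m)+\varepsilon_m+2\varepsilon_{m+1}\le\max L_mf+3\varepsilon_m\le\max\Psi(f\circ p_m)+5\varepsilon_m .
\]
We may replace $f$ by $f^{(k)}$ and let $k\to\infty$. By density $\nu(F)\le\max\Psi(F)$ for all $F\in C(X,\R)$. The Hahn--Banach theorem shows that $\nu$ comes from $T$.

Finally, the last condition of Step 2 makes $\Psi(f\circ p_m)$ strictly positive for every nonzero $f\ge0$ in $\F_m$. Hence all invariant measures have full support, and $\alpha$ is minimal.
\end{proof}

\subsection{Extensions by compact groups}
Let $\G$ be a compact connected metrizable abelian group. Its dual is countable and torsion-free, so it embeds in $\R$. This gives a homomorphism $\eta\colon\R\to\G$ such that $\chi(\eta(s))=e^{2\pi ir_\chi s}$ with $r_\chi\ne0$ for every nontrivial character $\chi$. A compact space with a free action of $\G$ is an inverse limit of principal torus bundles over its orbit space, by Gleason's theorem.

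\begin{lemma}\label{lem:generic}
Let $(X,\alpha)$ be a system with the SBP. Let $\G$ act freely on a compact space $P$ with quotient map $\pi\colon P\to X$, and let $\beta$ be a homeomorphism which commutes with $\G$ and covers $\alpha$. There is $f\in C(X,\R)$, of integral zero for all invariant measures, such that
\[
\beta_f(p)=\eta(f(\pi p))\,\beta(p)
\]
defines a system with the SBP for which $\pi_*\colon M^1_{\beta_f}(P)\to M^1_\alpha(X)$ is bijective.
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the closure of $\{g\circ\alpha-g:g\in C(X,\R)\}$. Fix $\varepsilon>0$, a nontrivial character $\chi$, and $\phi\in C(P)$ with $\norm\phi\le1$ and $\phi(kp)=\chi(k)\phi(p)$. Put $r=r_\chi$. The set of $f\in\mathcal B$ such that $|\nu(\phi)|<4\varepsilon$ for all $\nu\in M^1_{\beta_f}(P)$ is open, by compactness. We show that it is dense.

Replacing $\beta$ by some $\beta_f$, it suffices to approximate $0$. The homeomorphism $p\mapsto\eta(g(\pi p))p$ conjugates $\beta$ to $\beta_{g\circ\alpha-g}$. So given $\delta>0$ we need $g$ with $\norm{g\circ\alpha-g}\le\delta$ and $|\nu(e^{2\pi irg}\phi)|<4\varepsilon$ for all $\nu\in M^1_\beta(P)$.

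Write $m(n)=\min(n,h-n)$. For complex numbers $a_0,\dots,a_{h-1}$ of modulus at most one,
\[
\frac1\delta\int_0^\delta\Bigl|\sum_na_ne^{2\pi irs\,m(n)}\Bigr|^2ds\le\sum_{n,n'}\min\Bigl(1,\frac1{\pi|r|\delta\,|m(n)-m(n')|}\Bigr)=O(h\log h).
\]
Thus for large $h$ there is always an $s\in[0,\delta]$ for which the sum has modulus at most $\varepsilon h$.

Take towers as in Lemma~\ref{lem:towers} with heights this large. Make the bases so small that, for all $p$ over $B_i$, the vector $(\phi(\beta^np))_{n<h_i}$ is uniformly within $\varepsilon$ of a unimodular multiple of one fixed vector $(a_n)$. Choose $s_i$ for this vector, and let $g$ be the tent function with slopes $s_i$. By invariance of $\nu$, the towers over the $B_i'$ contribute at most $2\varepsilon$ to $\nu(e^{2\pi irg}\phi)$. Their complement contributes at most $\varepsilon$. This proves density.

By Baire's theorem there is $f\in\mathcal B$ such that all $\beta_f$-invariant measures annihilate all nontrivial spectral subspaces of $\G$. These measures are then $\G$-invariant. Hence they are determined by their images in $X$ and have full support, so $\beta_f$ is minimal. In a local trivialization of one of the torus bundles they are products with Haar measure. Products of open sets with null boundary and small balls therefore show the SBP.
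\end{proof}

If $\Sigma'$ is a free $\G$-space over a compact connected space $\Sigma$, the Leray sequences of the torus bundles give, in the limit, an exact sequence
\begin{equation}\label{eq:five}
0\to H^1(\Sigma;R)\to H^1(\Sigma';R)\to\widehat\G\otimes R\to H^2(\Sigma;R)\to H^2(\Sigma';R)
\end{equation}
for $R=\Z$ or $\Z/p$. Up to sign, the map into $H^2(\Sigma;R)$ sends a character to the Chern class of the associated line bundle.

We call a factor map between systems with the SBP \emph{neutral} if it induces a bijection on invariant measures, and an isomorphism on $H^1(\,\cdot\,;R)$ of the mapping tori for $R=\Z$ and all $R=\Z/p$. Neutral extensions preserve rotation numbers, and inverse limits of neutral extensions are neutral. They also preserve torsion-freeness of $H^2(\Sigma_\alpha)$, since the elements killed by $p$ form the cokernel of $H^1(\Sigma_\alpha)\to H^1(\Sigma_\alpha;\Z/p)$.

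\begin{lemma}\label{lem:kill}
Let $(X,\alpha)$ have the SBP, and suppose that $H^2(\Sigma_\alpha)$ is torsion-free. There is a neutral extension in whose mapping torus all classes of $H^2(\Sigma_\alpha)$ vanish. A given line can be lifted to it.
\end{lemma}
\begin{proof}
Let $\G$ be the dual of the countable group $H^2(\Sigma_\alpha)$. Write this group as an increasing union of finitely generated subgroups. Principal torus bundles are classified by their Chern classes, so the inclusions of these subgroups define a tower of torus bundles. Its limit is a free $\G$-space $\Sigma'$ over $\Sigma_\alpha$ for which $\widehat\G\to H^2(\Sigma_\alpha)$ is the identity. If a line is given, then $H^2(\Sigma_\alpha/\Lambda)\cong H^2(\Sigma_\alpha)$. We then perform the construction over $\Sigma_\alpha/\Lambda$, so that $\Sigma'$ has a section over $\Lambda$.

Let $P$ be the part of $\Sigma'$ over $X$. By the covering homotopy property, applied successively in the tower, $\Sigma'$ is the mapping torus of an equivariant lift $\beta$ of $\alpha$ to $P$. Replace $\beta$ by $\beta_f$ from Lemma~\ref{lem:generic}. The two lifts are equivariantly isotopic over $\alpha$, so $\Sigma'$ is still the mapping torus. The map $H^2(\Sigma_\alpha)\otimes R\to H^2(\Sigma_\alpha;R)$ is injective. By \eqref{eq:five} the extension is neutral and kills $H^2(\Sigma_\alpha)$.

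The section over $\Lambda$ consists of a path $p$ in $P$ over $\lambda|_{[0,1]}$ and a path $k$ in $\G$ with $k(0)=1$ and $p(1)=k(1)\beta_f(p(0))$. The path $t\mapsto k(t)^{-1}p(t)$ gives a lift of the line.
\end{proof}

\subsection{Blowing up null sets}
Let $(X,\alpha)$ be a system, $N\subset X$ a closed null set, $W$ a compact connected space, and $v\colon X\setminus N\to W$ a continuous map. The \emph{blow-up} is the compact space
\[
X[v]=\{(x,(w_k)_k)\in X\times W^\Z:w_k=v(\alpha^kx)\text{ whenever }\alpha^kx\notin N\},
\]
with the homeomorphism given by $\alpha$ and the shift. Call $x\in X$ \emph{generic} if its orbit misses $N$. Call $v$ \emph{saturated} if the points of $X[v]$ over generic points are dense.

\begin{lemma}\label{lem:blow}
If $v$ is saturated, then $X[v]$ is a system. The projection to $X$ induces a bijection on invariant measures, and an isomorphism on $H^1(\,\cdot\,;R)$ of the mapping tori for every $R$. If $X$ has the SBP, so does $X[v]$. Lines which miss $N$ lift.
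\end{lemma}
\begin{proof}
The fibers over generic points are singletons, and the other points of $X$ form a null set. This gives the statements on measures and lines. A minimal subset of $X[v]$ maps onto $X$, so it contains all singleton fibers and is everything.

The map of mapping tori has connected fibers. By the Leray sequence it is injective on $H^1$, and its image consists of the classes which vanish on all fibers. For any class, the set of points over which it does not vanish is closed. This set is invariant under the suspension flow, since the flow consists of maps homotopic to the identity. It misses the generic points, so it is empty by minimality.

For the SBP, let $X_F$ be the image of $X[v]$ in $X\times W^F$, where $F\subset\Z$ is finite. Let $N_F\subset X_F$ be the closed null set lying over $\bigcup_{k\in F}\alpha^{-k}N$. Its complement is homeomorphic to an open subset of $X$. Let $O_1,O\subset X_F$ be open with $\overline{O_1}\subset O$. Cover $\overline{O_1}\setminus N_F$ by countably many open subsets of $O\setminus N_F$ with null boundary, forming a family which is locally finite outside $N_F$. Their union with $O_1$ is an open set between $O_1$ and $O$ with null boundary.
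\end{proof}

We need two kinds of blow-up. The first lowers the dimension.

\begin{lemma}\label{lem:circle}
Let $(X,\alpha)$ have the SBP, let $C\subset X$ be closed, and let $g\colon C\to\T$ be continuous. There is a neutral extension $\pi\colon X'\to X$ such that $g\circ\pi$ extends continuously to $X'$. A given line $\lambda$ can be lifted to $X'$.
\end{lemma}
\begin{proof}
We extend $g$ successively over closed sets $C_1=C,C_2,\dots$. Given $C_k$, extend first over the arc $\lambda[-k,k]$ if there is a line. Then extend over the closure of an open neighborhood $O$ with null boundary. Finally, use the value $1$ on a compact set disjoint from $\overline O$. Choose this set so large that its union $C_{k+1}$ with $\overline O$ has measure greater than $1-1/k$ for all invariant measures. We obtain an extension $v\colon X\setminus N\to\T$ of $g$, where $N=X\setminus\bigcup_kC_k$ is closed and null and misses $C$ and the line.

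It remains to make $v$ saturated. Consider triples $(F,a,(t_k)_{k\in F})$. Here $F\subset\Z$ is finite and nonempty, $a$ lies in a fixed countable dense subset of $\bigcap_{k\in F}\alpha^{-k}N$, and the $t_k$ are roots of unity. List these triples so that each occurs infinitely often. For the $j$-th triple choose a generic point $x_j$ within $1/j$ of $a$, such that for $k\in F$ the point $\alpha^kx_j$ is outside $C$ and within $1/j$ of $N$. We can choose the $x_j$ in different orbits.

The points $\alpha^kx_j$ form a closed discrete subset of $X\setminus N$. By Tietze's theorem we can multiply $v$ by a function $e^{2\pi ih}$, with $h=0$ on $C$, to achieve $v(\alpha^kx_j)=t_k$ in every case. To approximate a point $(x,(w_k))$ in the coordinates $|k|\le n$, let $F$ be the set of those $|k|\le n$ with $\alpha^kx\in N$. Use triples with $a$ near $x$ and $t_k$ near $w_k$, or any generic point near $x$ if $F$ is empty. The other coordinates are continuous at $x$. So $v$ is saturated, and the coordinate $w_0$ on $X'=X[v]$ is the required extension.
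\end{proof}

The second kind has $N=\{y\}$. Then $v$ is saturated as soon as it maps every punctured neighborhood of $y$ onto a dense subset of $W$. If $W$ is path-connected, there is such a map of the form $v=c\circ r$, where $r$ is the distance from $y$ and $c\colon(0,\infty)\to W$ is continuous. One simply prescribes $c$ along a sequence of values of $r$ decreasing to zero.

\begin{lemma}\label{lem:point}
If $N=\{y\}$ and $v$ is saturated, then $\dim X[v]\le\max(\dim X,\dim W)$. If $h^*$ denotes cohomology or $K$-theory, then
\[
h^*(X[v])=h^*(X)\oplus\bigoplus_{k\in\Z}w_k^*\,\widetilde h^*(W).
\]
The homeomorphism shifts the summands, and the $k$-th summand is detected by restriction to the fiber over $\alpha^{-k}y$.
\end{lemma}
\begin{proof}
Adjoining the single coordinate $w_0$ gives a space $X_0$ which is the union of $X\setminus\{y\}$ and a closed copy of $W$. The dimension bound for $X_0$ follows from the sum theorem. The map $w_0$ retracts $X_0$ onto $W$, so $\widetilde h^*(X_0)=h^*(X\setminus\{y\})\oplus\widetilde h^*(W)$. Adjoin the other coordinates one at a time, and pass to the inverse limit.
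\end{proof}

\begin{lemma}\label{lem:W}
For countable abelian groups $S$ and $G$ there is a compact path-connected space $W$ with $\dim W\le3$, $H^1(W)=0$, $H^2(W)=S$ and $H^3(W)=G$, such that every element of $H^2(W)$ is pulled back from the generator of $H^2(S^2)$.
\end{lemma}
\begin{proof}
Take a free resolution $0\to F_1\to F_0\to S\to0$ of countable rank, with matrix $(m_{ij})$. Let $E_0$ and $E_1$ be shrinking wedges of circles with $H^1(E_l)=F_l$. Map the $i$-th circle of $E_0$ to the possibly infinite concatenation which runs $m_{ij}$ times around the $j$-th circle of $E_1$. This is continuous, because for each $j$ only finitely many $m_{ij}$ are nonzero. The mapping cone $W_S$ has dimension at most two, with $H^1=0$ and $H^2=S$. By Hopf's theorem its two-dimensional classes come from maps to $S^2$. Let $W$ be the wedge of $W_S$ and the suspension of $W_G$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:base}}
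Let $H_0$ be the set of elements of $H$ having a nonzero multiple in $\Z u$. We identify $H_0$ with a subgroup of $\mathbb Q$ so that $u=1$. Let $\Omega$ be the group of characters of $H_0$ which are trivial on $u$, with the rotation by the character $h\mapsto e^{2\pi ih}$.

If $H_0$ is not cyclic, then $\Omega$ is an odometer, and we put $Z=\Omega$. If $H_0=\frac1d\Z$, then $\Omega$ has $d$ points. In this case let $Z$ be the tower of constant height $d$ over the uniquely ergodic system on $S^3$. In both cases $Z$ is uniquely ergodic and factors onto $\Omega$, and its mapping torus has $H^1=H_0$ and $H^2=0$.

Proposition~\ref{prop:simplex} gives a finite-dimensional system $(X_1,\alpha_1)$ with the same properties, except that its simplex of invariant measures is $T$. Let $q\colon X_1\to\Omega$ be the factor map. If $H=H'\oplus\Z u$, then $Z=S^3$ and $X_1$ contains a line $\lambda$.

Integration is a surjection $C(X_1,\R)\to\Aff T$. Choosing preimages on a basis of $H\otimes\mathbb Q$ which contains $u$, we lift $\rho$ to a homomorphism $h\mapsto f_h\in C(X_1,\R)$ with $f_u=1$. Put
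\[
P=\{(x,k)\in X_1\times\widehat H:k|_{H_0}=q(x)\},\qquad\beta(x,k)=\bigl(\alpha_1x,\ h\mapsto k(h)e^{2\pi if_h(x)}\bigr).
\]
The dual $\G$ of $H/H_0$ is connected and acts freely on $P$. Apply Lemma~\ref{lem:generic}. This changes each $f_h$ by a function with integral zero, and leaves $f_h$ unchanged for $h\in H_0$. So we may assume that $(P,\beta)$ is a system with the SBP and with simplex $T$.

The functions $g_h(x,k,t)=k(h)e^{2\pi itf_h(x)}$ on $\Sigma_\beta$ define a homomorphism $H\to H^1(\Sigma_\beta)$, with $g_u=e^{2\pi it}$ and $\rot(g_h)=\rho(h)$. On each $\G$-orbit $g_h$ is a multiple of the character $h$. Comparing \eqref{eq:five} with the exact sequence
\[
0\to H_0\otimes R\to H\otimes R\to\widehat\G\otimes R\to0
\]
shows that $H\otimes R\cong H^1(\Sigma_\beta;R)$ for $R=\Z$ and $R=\Z/p$. In particular $H^2(\Sigma_\beta)$ is torsion-free.

If $H=H'\oplus\Z u$, then $P=X_1\times\widehat{H'}$. We lift $\lambda$ by giving it the second coordinate $h\mapsto e^{2\pi itf_h(\lambda(0))}$ for $t\in[0,1]$. For $h\in H'$, the function $g_h$ has winding $f_h(\lambda(1))$ along each of the two arcs of the lifted loop, and these arcs have the same initial point and the same end point. So $g_h$ has degree zero on the loop.

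Starting from $P$, we now build a tower of neutral extensions, lifting the line at each step. At odd steps we apply Lemma~\ref{lem:kill}, and at even steps Lemma~\ref{lem:circle}. For each space in the tower, fix a countable family of closed sets such that every neighborhood of a closed set contains a member containing that set. Each member has only countably many homotopy classes of maps to $\T$. So we can arrange that a representative of each such class is extended at some later step.

Let $X$ be the inverse limit. It is a neutral extension of $P$, and $H^2(\Sigma_\alpha)=0$. A map from a closed subset of $X$ to $\T$ is homotopic to the restriction of a pullback of one of the representatives. It therefore extends over $X$, by Borsuk's homotopy extension theorem. Hence $\dim X\le1$.\qed

\section{The stably finite case}\label{sec:finite}

Let $A$ be as in part (1) or part (2) of Theorem~\ref{thm:A}. Write $G_i=K_i(A)$, and let $S$ be the torsion subgroup of $G_0$. The pairing factors through $G_0/S$. We apply Theorem~\ref{thm:base} with $T=T(A)$ and the following data.
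\begin{itemize}
\item In the unital case, $H=G_0/S$ and $u$ is the class of the unit. We put $\Lambda=\emptyset$ and choose any point $z\in X$.
\item In the projectionless case, $H=(G_0/S)\oplus\Z u$ with $\rho(u)=1$. We let $\Lambda$ be the loop of the line $\lambda$ and put $z=\lambda(0)$.
\end{itemize}
Write $\Sigma=\Sigma_\alpha$. In both cases
\[
H^1(\Sigma,\Lambda)=G_0/S,\qquad H^q(\Sigma,\Lambda)=0\quad(q\ge2).
\]
Fix a point $y\in X$ which lies neither on the orbit of $z$ nor on the line.

\subsection{A free presentation}
\begin{lemma}\label{lem:free}
There is a sequence of distinct points $y_n$ in the orbit of $y$, converging to $z$, with the following property. For $Y=\{z,y_1,y_2,\dots\}$, the group $H_Y=H^1(\Sigma,\Lambda\cup Y)$ is free abelian. In the unital case the class $u_Y$ of $e^{2\pi it}$ belongs to a basis.
\end{lemma}
\begin{proof}
Let $g\colon\Sigma\to\T$ be homotopically nontrivial, and let $O$ be a neighborhood of $z$ in $X$. We claim that $g$ has winding of modulus at least one along some segment of the orbit of $y$ with both ends in $O$. Otherwise the Birkhoff sums of $w_g$ along this orbit are bounded, since visits to $O$ have bounded gaps. By the Gottschalk--Hedlund theorem, $w_g=h\circ\alpha-h$ with $h$ continuous. Then $g(\cdot,0)e^{-2\pi ih}$ is invariant, hence constant, and $g$ has a continuous logarithm. This proves the claim.

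Choose a representative for each nonzero element of $H$, and list these so that each occurs infinitely often. For the $j$-th entry choose a segment as in the claim, with ends within $1/j$ of $z$. Let the $y_n$ consist of all these end points, together with $y$ and $\alpha y$.

Winding along the orbit segment from $y_m$ to $y_n$ is a homomorphism $H^1(\Sigma,Y)\to\Z$. We show that these homomorphisms separate points. Let $\tilde g\colon\Sigma\to\T$ be equal to one on $Y$.

Suppose first that $\tilde g=ge^{2\pi ih}$ for one of the chosen representatives $g$. The windings of $\tilde g$ and $g$ along a segment differ by the difference of the values of $h$ at its ends. This difference tends to zero as the ends tend to $z$. So $\tilde g$ has nonzero winding along one of the chosen segments.

Otherwise $\tilde g=e^{2\pi ih}$, and the windings are the numbers $h(y_n)-h(y_m)$. If they all vanish, then $h$ is a constant integer on $Y$, and $\tilde g$ is trivial in $H^1(\Sigma,Y)$.

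Hence the countable group $H^1(\Sigma,Y)$ embeds in $\Z^\N$, and it is free by Specker's theorem. Since $H^0(\Lambda\cup Y,Y)=0$, it contains $H_Y$ as a subgroup. Finally, $u_Y$ has winding one along the segment from $y$ to $\alpha y$, so it spans a direct summand.
\end{proof}

Let $e_n\in H_Y$ be the class of $e^{2\pi ig}$, where $g\in C(\Sigma,\R)$ restricts on $\Lambda\cup Y$ to the indicator function of $y_n$. The sequence of the triple $(\Sigma,\Lambda\cup Y,\Lambda)$ gives
\begin{equation}\label{eq:pres}
0\to\bigoplus_n\Z e_n\to H_Y\to G_0/S\to0 .
\end{equation}
By Lemma~\ref{lem:free} the quotient map lifts to a homomorphism $\psi\colon H_Y\to G_0$, and in the unital case we can arrange that $\psi(u_Y)=[1_A]$. Put $s_n=\psi(e_n)\in S$. Then $(\gamma,s)\mapsto\psi(\gamma)+s$ induces an isomorphism
\begin{equation}\label{eq:pushout}
(H_Y\oplus S)/\langle(e_n,-s_n):n\in\N\rangle\cong G_0 .
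\end{equation}

\subsection{The line bundle}
Take $W$ from Lemma~\ref{lem:W} with $H^2(W)=S$ and $H^3(W)=G_1$. Let $(X_1,\alpha_1)$ be the blow-up of $X$ at $y$ by a saturated map $c\circ r$ with values in $W$. The point $z$ and the line lift uniquely to $X_1$, and we keep their names. Write $y_n=\alpha^{k_n}y$, and regard $r_n=r\circ\alpha^{-k_n}$ as a function on $X_1$. Its zero set is the fiber $W_n\cong W$ over $y_n$.

Let $\mathcal H$ be the Hopf bundle over $S^2$. Choose maps $g_n\colon W\to S^2$ with $c_1(g_n^*\mathcal H)=-s_n$. After composing them with rotations, we may assume that their values at a base point of $W$ form a dense sequence in $S^2$. Choose $\varepsilon_n>0$ so that the sets $\{r_n\le3\varepsilon_n\}$ are pairwise disjoint, converge to $z$, and miss $z$ and the arc $\lambda[0,1]$.

Fix a point $*\in S^2$. Define $v_n\colon X_1\to S^2$ to be $g_n\circ w_{-k_n}$ on $\{r_n\le\varepsilon_n\}$. On $\{\varepsilon_n\le r_n\le2\varepsilon_n\}$ let it follow a path to $*$, as a function of $r_n$, and let it be $*$ elsewhere. Outside $W_n$ the map $v_n$ has the form $c_n\circ r_n$ for a continuous map $c_n\colon(0,\infty)\to S^2$. Put $L_n=v_n^*\mathcal H$. The $v_n$ combine to a continuous map
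\[
v\colon X_1\setminus\{z\}\to S^2,
\]
equal to $v_n$ on $\{r_n\le3\varepsilon_n\}$ and to $*$ outside these sets. It is saturated by the choice of the base point values.

We can now define the model $\E=\Gamma_0(L,\theta)$ over a space $X'$.
\begin{itemize}
\item In the unital case, $X'=X_1[v]$ is the blow-up at $z$, the map $\theta$ is its minimal homeomorphism, and $L=w_0^*\mathcal H$.
\item In the projectionless case, $X'=X_1\setminus\{\lambda(1)\}$ and $U=X_1\setminus\lambda[0,1]$. We put $\theta=\alpha_1|_U$ and $L=v^*\mathcal H|_U$. Note that $V=X_1\setminus\lambda[1,2]$ is contained in $X'$, and that $\Sigma_\theta=\Sigma_{\alpha_1}\setminus\Lambda$.
\end{itemize}
In both cases $\dim X'\le3$.

\begin{lemma}\label{lem:traces}
The partial automorphism $\theta$ is free and minimal, and $\CP(\E)$ is classifiable with $T(\CP(\E))\cong T$. In the projectionless case all densely finite lower semicontinuous traces are bounded.
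\end{lemma}
\begin{proof}
The unital case follows from Lemma~\ref{lem:blow} and Section~\ref{sec:prelim}. In the other case, an $\alpha_1$-orbit meets $\lambda[0,1]$ in at most one point, except for the orbit containing $\lambda(0)$ and $\lambda(1)$. As $\lambda(1)$ has been removed, every $\theta$-orbit contains a half-orbit of $\alpha_1$. So $\theta$ is minimal, and $\CP(\E)$ is simple. It has finite nuclear dimension by Lemma~\ref{lem:ash}.

Let $\mu$ be a $\theta$-invariant Radon measure on $X'$, and let $C\subset X'$ be compact with nonempty interior. The sets $\theta^{-k}(\lambda[0,1))$, $k\ge0$, are disjoint, and every backward orbit visits $C$ infinitely often. Since $\mu(C)<\infty$, these sets have measure zero. The same argument applies to the forward images of $\lambda(1,2]$. Thus $\mu$ gives no mass to the line, and it is $\alpha_1$-invariant. It is finite, because finitely many translates of $C$ cover $X_1$.

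Since $C_0(X')$ contains an approximate unit of $\CP(\E)$, every densely finite lower semicontinuous trace is bounded. The tracial states correspond to $M^1_{\alpha_1}(X_1)\cong T$. This correspondence is continuous on the compact set $T$, and hence a homeomorphism.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Since $\dim X\le1$, Lemma~\ref{lem:point} shows that $H^2(X_1)=\bigoplus_\Z S$ and $H^3(X_1)=\bigoplus_\Z G_1$, with the shift actions. In the unital case the second blow-up adds $\bigoplus_\Z\Z$ in degree two, generated by the translates of $c_1(L)$. In the projectionless case, removing a point or an arc does not affect these degrees. So in both cases $\delta_2$ and $\delta_3$ are injective, and $\coker\delta_3=G_1$. The group $\coker\delta_2$ is $S\oplus\Z[c_1(L)]$ in the unital case and $S$ in the other.

The blow-ups do not change the cohomology of the mapping torus in degrees at most two. Hence $H^1(\Sigma_\theta)=G_0/S$ and $H^2(\Sigma_\theta)=0$. In the projectionless case we also have $H^0(\Sigma_\theta)=0$.

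Let $U'$ be the part of the domain of $\theta$ which does not lie over $Y$, and put $\theta'=\theta|_{U'}$. Trivialize $\mathcal H$ along each path $c_n$, starting from one fixed unit vector at $*$. This gives a section $\sigma$ of $L$ of norm one over $U'$. The space $\Sigma_{\theta'}$ is the preimage of $\Sigma\setminus(\Lambda\cup Y)$. Pulling back and applying \eqref{eq:Phi}, we obtain a homomorphism
\[
\Phi\colon H_Y\to K_0(\CP(\E))
\]
such that $\det\circ\,\Phi$ is the quotient map in \eqref{eq:pres}. In particular $\det$ is surjective. Lemma~\ref{lem:K3} now gives $K_1(\CP(\E))\cong G_1$ and an exact sequence
\begin{equation}\label{eq:K0}
0\to S\to K_0(\CP(\E))\xrightarrow{\ \det\ }G_0/S\to0 .
\end{equation}

We claim that $\Phi(e_n)=s_n$. Let $\chi\colon X'\to[0,1]$ be equal to one on $\{r_n\le2\varepsilon_n\}$ and compactly supported in $\{r_n<3\varepsilon_n\}$. The pullback of $e_n$ is represented by $e^{2\pi ig}$, where
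\[
g(x,t)=(1-t)\,\chi(\theta^{-1}x)+t\,\chi(x).
\]
The first component of $j_\sigma(e^{2\pi ig})$ is $\exp(2\pi i\,\chi\circ\theta^{-1})$. Contract it to $1$ by scaling the exponent, and append the corresponding paths at both ends of the second component. This deforms $j_\sigma(e^{2\pi ig})$ to a unitary over the ideal $SD$. The resulting loop is homotopic to the concatenation of the three paths
\begin{equation}\label{eq:loop}
s\mapsto\exp(2\pi is\chi\,p_{1/2}),\qquad t\mapsto\exp(2\pi i\chi\,p_t),\qquad s\mapsto\exp(2\pi i(1-s)\chi\,p_1),
\end{equation}
where $s\in[0,1]$ and $t\in[\frac12,1]$. Here $p_{1/2}=1\oplus0$ and $p_1=0\oplus1$. The middle path equals $1$ wherever $\chi\in\{0,1\}$, so it involves $\sigma$ only on $\{0<\chi<1\}$.

We compute the class of \eqref{eq:loop} in $K_1(SD)=K^0(X')$. In the projectionless case we may do this in $K^0(X_1)$, into which $K^0(X')$ injects. On $\{\chi>0\}$ we have $L=L_n$. On $\{\chi<1\}$ the bundle $L_n$ has a constant trivialization, which agrees with $\sigma$ on $\{0<\chi<1\}$. So we may replace $L$ by $L_n$, and define $p_t$ on all of $\{\chi<1\}$. Now deform $\chi$ linearly to the constant function $1$. The middle path remains well defined, and it becomes constant. What is left is the Bott loop of $[1]-[L_n]$.

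The class $c_1(L_n)$ restricts to $-s_n$ on $W_n$, and to zero on all other fibers. Hence the image of $[1]-[L_n]$ in $S$ is $s_n$. This proves the claim.

By \eqref{eq:pres}, \eqref{eq:K0} and the claim, the map $H_Y\oplus S\to K_0(\CP(\E))$, $(\gamma,s)\mapsto\Phi(\gamma)+s$, is surjective, and its kernel is generated by the elements $(e_n,-s_n)$. Comparing with \eqref{eq:pushout} gives an isomorphism $G_0\cong K_0(\CP(\E))$ which is compatible with the maps to $G_0/S$. In the unital case it sends $[1_A]=\psi(u_Y)$ to $\Phi(u_Y)=[1]$. By Proposition~\ref{prop:thom} and Theorem~\ref{thm:base}, it intertwines the pairings with $T$.

In the projectionless case, $\rho_A(G_0)$ contains no strictly positive function. So $\CP(\E)$ is stably projectionless, and it has continuous scale by Lemma~\ref{lem:traces}. In both cases Theorem~\ref{thm:class} gives $A\cong\CP(\E)$. The statement on stable isomorphism follows from the reduction recalled in Section~\ref{sec:prelim}.\qed

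\section{The purely infinite case}\label{sec:infinite}

Let $\alpha$ be a minimal homeomorphism of a compact space $X$, let $\V$ be a vector bundle with rank function $d$, and put $\E=\Gamma(\V,\alpha)$. With $[\E]=[\V]\cdot\alpha^*$, Pimsner's sequence \cite[Theorem 8.6]{Kat} gives
\begin{equation}\label{eq:pimsner}
0\to\coker\bigl(1-[\E]|_{K^i(X)}\bigr)\to K_i(\CP(\E))\to\ker\bigl(1-[\E]|_{K^{1-i}(X)}\bigr)\to0 .
\end{equation}

\subsection{Obstructions}
\begin{lemma}\label{lem:div}
If a prime $p$ divides some value of $d$, then both $K$-groups of $\CP(\E)$ are uniquely $p$-divisible.
\end{lemma}
\begin{proof}
Let $C$ be a closed set with nonempty interior over which $\V$ is trivial of rank $pm$. Then $\nu=[\V]-pm$ lifts to $K^0(X,C)$. By minimality, the sets $\alpha^{-k}C$ with $0\le k<N$ cover $X$ for some $N$. Hence $\prod_{k<N}(\alpha^k)^*\nu=0$, and $\prod_{k<N}(\alpha^k)^*[\V]$ is divisible by $p$.

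It follows that $[\E]^N$ is $p$ times an endomorphism of $K^*(X)$. So $1-[\E]$ is invertible on both the kernel and the cokernel of multiplication by $p$. Equivalently, $p$ is invertible on both the kernel and the cokernel of $1-[\E]$. Now use \eqref{eq:pimsner}.
\end{proof}

\begin{lemma}\label{lem:finite}
Suppose that $d$ is not identically one and that $K_0(\CP(\E))$ is finite. Then $X$ has finitely many connected components. If $n$ is the product of the ranks over them, then $\Z/(n-1)$ is a quotient of $K_0(\CP(\E))$.
\end{lemma}
\begin{proof}
Let $Q$ be the cokernel of $f\mapsto f-d\cdot(f\circ\alpha)$ on $C(X,\Z)$. Taking ranks in \eqref{eq:pimsner} shows that $Q$ is a subquotient of $K_0(\CP(\E))$. So $mQ=0$ for some $m\ge1$. For every nonempty clopen set $B$ there is therefore $f\in C(X,\Z)$ with
\[
f(\alpha x)=\bigl(f(x)-m1_B(x)\bigr)/d(x).
\]
Choose $l$ such that every orbit segment of length $l$ meets $\{d\ge2\}$. Then
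\[
|f(\alpha^lx)|\le\tfrac12|f(x)|+lm,\qquad f(\alpha^lx)\le\tfrac12\max(f(x),0).
\]
Thus $-2lm\le f\le0$, independently of $B$. After a visit to $B$ the function $f$ is strictly negative forever. While the orbit stays outside $B$, its modulus is at least halved every $l$ steps. As $f$ is integer-valued, the return times to $B$ are bounded independently of $B$.

If $X$ had infinitely many components, the minimal homeomorphism induced on the space of components would have no periodic points. There would then be clopen sets with arbitrarily long return times. So there are finitely many components. They are permuted cyclically, and $Q\cong\Z/(n-1)$. Finally, a subquotient of a finite abelian group is isomorphic to a quotient.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(1) and (3)]
Simplicity implies that $\theta$ is minimal. An inductive limit of subhomogeneous algebras is not purely infinite. So $\theta$ is a homeomorphism of a compact space, by Lemma~\ref{lem:ash}. The bundle is not a line bundle, since otherwise there would be a trace \cite[Proposition 4.22]{K1}. Lemma~\ref{lem:div} gives unique $p$-divisibility, and absorption of $M_{p^\infty}$ follows from Theorem~\ref{thm:class}.

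If the $K$-groups are finitely generated, they are therefore finite. The number $n$ from Lemma~\ref{lem:finite} satisfies $(*)$, because Lemma~\ref{lem:div} applies to each of its prime factors.
\end{proof}

\subsection{Realization}
\begin{proof}[Proof of Theorem~\ref{thm:B}(2)]
Write $G_i=K_i(A)$. Let $\phi\colon G_0\to\Z/(n-1)$ be surjective, with kernel $S$, and choose $g\in G_0$ with $\phi(g)=1$. Then $S$ is uniquely $n$-divisible. With $s=(n-1)g\in S$ we have
\[
G_0\cong(\Z\oplus S)/\langle(n-1,-s)\rangle,
\]
where $g$ corresponds to $(1,0)$.

By \cite{DPS18} there is a finite-dimensional system whose space has the $K$-theory of a point. Let $(X,\alpha)$ be its blow-up at a point by the space $W$ of Lemma~\ref{lem:W}, with $H^2(W)=S$ and $H^3(W)=G_1$. By Lemma~\ref{lem:point},
\[
K^0(X)=\Z\oplus S[t,t^{-1}],\qquad K^1(X)=G_1[t,t^{-1}],
\]
and $\alpha^*$ is multiplication by $t$ on the reduced groups. Products of reduced classes vanish, since they are detected on the fibers and vanish on $W$ for reasons of dimension.

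For $a\in S$ let $L_a$ be the pullback under $w_0$ of the line bundle on $W$ with Chern class $a$, so that $[L_a]=1+a$. Put $\V_0=\C^{n-1}\oplus L_{-s}$ and $\E_0=\Gamma(\V_0,\alpha)$. On the reduced groups $1-[\E_0]$ is multiplication by $1-nt$. This is injective, with cokernels $S[1/n]=S$ and $G_1[1/n]=G_1$. Moreover $(1-[\E_0])(1)=(1-n)+s$. By \eqref{eq:pimsner}, the Kirchberg algebra $\CP(\E_0)$ has the invariant $(G_0,g,G_1)$.

It remains to adjust the unit. Write $[1_A]=kg+a$ with $k\ge2$ and $a\in S$. Let $X\times\{0,\dots,k-1\}$ be the tower of height $k$ over $(X,\alpha)$. Equip the floors $0,\dots,k-3$ with the trivial line bundle, the floor $k-2$ with $L_a$, and the floor $k-1$ with $L_a^*\otimes\V_0$. Let $\E$ be the resulting correspondence, and let $1_j$ be the indicator function of the $j$-th floor.

The projection $1_0$ is full in $\CP(\E)$. The product of the bundles along the tower is $\V_0$, so the gauge-invariant uniqueness theorem identifies the corner $1_0\CP(\E)1_0$ with $\CP(\E_0)$. By covariance, $1_{j+1}$ is equivalent to the projection describing the bundle on the $j$-th floor. Hence the unit of $\CP(\E)$ has the class $(k-1)g+[L_a]=kg+a$. Theorem~\ref{thm:class} gives $A\cong\CP(\E)$.
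\end{proof}

\end{document}
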